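\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumitem}
\usepackage[colorlinks,citecolor=green,linkcolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Problem}[Th]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hm}{\mathcal{H}^{n-1}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\dist}{\operatorname{dist}}

\title{Traces of $W^1_1$ and $BV$ functions to arbitrary subsets of $\mathbb{R}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $n\ge 2$. For an arbitrary closed set $E\subset\R^n$ we describe the trace-space of $W^1_1(\R^n)$ to $E$ by a Douglas-type integral, and we show that every finite-dimensional space of traces has a linear extension operator. For an arbitrary measurable set $E$ we describe the restrictions of $BV(\R^n)$ to $E$ and construct a bounded linear extension operator. All constants depend only on $n$. The proofs rest on a partition theorem for arbitrary pseudometrics on the grid $\Z^n$.
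\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent
The trace problem asks how to tell, from a set $E\subset\R^n$ and the values of a function on $E$ alone, whether the function extends to an element of a given space, and how large the best extension is. For spaces of smoothness at most one, the usual answers involve local oscillations, and the proofs use the maximal theorem or Hardy's inequality. These tools fail for $W^1_1(\R^n)$ and $BV(\R^n)$. In this paper we treat these two spaces with no assumption on the geometry of $E$.

To state the problem, fix $n\ge2$ and put $\|F\|_{W^1_1}:=\|F\|_{L_1}+\|\nabla F\|_{L_1}$ and $\|F\|_{BV}:=\|F\|_{L_1}+|DF|(\R^n)$. Every $F\in W^1_1(\R^n)$ has a representative $\bar F$ for which $\Hm$-almost every point is a Lebesgue point. For a closed set $E$, the \emph{trace} $\Tr F$ is the class of $\bar F|_E$ modulo $\Hm$-null sets, and $W^1_1|_E$ is the space of all traces. For a Lebesgue measurable set $E$, we denote by $BV|_E\subset L_1(E)$ the space of restrictions to $E$ of functions in $BV(\R^n)$, modulo Lebesgue null sets. Both spaces carry the quotient norm. The following is the endpoint form of \cite[Problem~A]{T1} and \cite[Problem~1.1]{Ch1}.

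\begin{Problem}\label{Pr}
Let $X\in\{W^1_1,BV\}$, and let $E$ be as above.
\begin{enumerate}
\item Decide which functions on $E$ belong to $X|_E$.
\item Express the norm of $X|_E$, up to constants, through the values of a function on $E$.
\item Decide to what extent an almost optimal extension can be chosen linearly.
\end{enumerate}
\end{Problem}

\textbf{Previously known results.}
Traces of $W^1_p(\R^n)$ to arbitrary closed sets were described by Shvartsman \cite{Shv} for $p>n$. In the same range, Fefferman, Israel and Luli \cite{FIL} constructed linear extension operators for all orders of smoothness. For $1<p\le n$, Vodop'yanov and Tyulenev \cite{VT} treated $d$-thick sets with $d>n-p$, and Tyulenev \cite{T1} obtained an almost sharp description for general compact sets; the case $p=1$ is set aside there as special. Chikalov \cite{Ch1} described traces of Besov and Lizorkin--Triebel spaces of smoothness $s<1$ to $d$-thick sets. Recently, Yang, Yuan and Zhao \cite{YYZ} obtained linear extension for second-order Sobolev spaces in the plane for $1<p<2$, and a two-point trace formula on weighted trees for $1<p<\infty$.

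For $p=1$ the results known to us concern special sets. Gagliardo \cite{Gag} proved that the trace-space of $W^1_1(\R^n)$ to a hyperplane is $L_1$. Peetre \cite{Pee} showed that in this case there is no bounded linear extension operator; see also \cite{PW}, and \cite{Ch2} for a counterpart for Besov spaces. Tyulenev \cite{T2} described traces of weighted $W^1_1$-spaces to Ahlfors--David regular sets of codimension one. The boundary of the snowflake domain is studied in \cite{KW}. Burago and Maz'ya \cite{BM} characterized the domains from which all $BV$ functions extend; their extension is built level set by level set and is not linear.

The \emph{aim of this paper} is to answer Problem~\ref{Pr} for arbitrary sets in every dimension.

\textbf{Main results.}
Let $\kappa$ be a Borel measure on $E$, and let $\Pi$ be a Borel measure on $\{(x,y)\in E\times E:x\ne y\}$. For a Borel function $\phi$ on $E$ that has an approximate gradient $\nabla\phi$ at Lebesgue-almost every point of $E$, set
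\begin{equation}\label{eq.N}
\N_E(\phi):=\int_E|\nabla\phi|\,dx+\int_E|\phi|\,d\kappa+\iint_{E\times E}|\phi(x)-\phi(y)|\,d\Pi(x,y).
\end{equation}
Traces of $W^1_1$-functions and Lipschitz functions on $E$ have such a gradient. The first term vanishes if $E$ has Lebesgue measure zero. Our \emph{first main result} concerns the Sobolev space.

\begin{Th}\label{Th.W}
For every closed set $E\subset\R^n$ there are a measure $\kappa$ and a symmetric measure $\Pi$ with the following properties. The measure $\kappa$ and the marginals of $\Pi$ vanish on $\Hm$-null sets, and:
\begin{enumerate}
\item a Borel function $\phi$ belongs to $W^1_1|_E$ if and only if $\phi=\sum_j\phi_j$ $\Hm$-a.e.\ on $E$, where the $\phi_j$ are compactly supported Lipschitz functions on $E$ with $\sum_j\N_E(\phi_j)<\infty$;
\item for every $\phi\in W^1_1|_E$,
\begin{equation}\label{eq.main}
C^{-1}\N_E(\phi)\le\|\phi\|_{W^1_1|_E}\le C\N_E(\phi);
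\end{equation}
\item for every finite-dimensional subspace $V\subset W^1_1|_E$ there is a linear operator $\Ext:V\to W^1_1(\R^n)$ with $\Tr\circ\Ext=\operatorname{Id}_V$ and $\|\Ext\|\le C$.
\end{enumerate}
The constant $C$ depends only on $n$.
\end{Th}

Let $\D_k$ be the family of half-open dyadic cubes of side $2^{-k}$. For a measurable set $E$, put $\D_k(E):=\{I\in\D_k:|I\cap E|\ge|I|/2\}$. For $I\in \D_k(E)$, let $\phi_I$ be the mean of $\phi$ over $I\cap E$. The \emph{second main result} gives a linear operator on the whole space of restrictions.

\begin{Th}\label{Th.BV}
For every measurable set $E\subset\R^n$ there are numbers $\kappa_k(I)\ge0$ and $\Pi_k(I,J)\ge0$, where $k\ge0$ and $I,J\in\D_k(E)$, with the following property. A function $\phi\in L_1(E)$ belongs to $BV|_E$ if and only if
\begin{equation}\label{eq.NBV}
\sup_{k\ge0}\Bigl(\sum_{I}\kappa_k(I)|\phi_I|+\sum_{I,J}\Pi_k(I,J)|\phi_I-\phi_J|\Bigr)<\infty,
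\end{equation}
and this supremum is equivalent to $\|\phi\|_{BV|_E}$. Moreover, there is a bounded, positive, linear operator $\Ext:BV|_E\to BV(\R^n)$ with $\Ext\phi=\phi$ a.e.\ on $E$. The norm of $\Ext$ and the equivalence constants depend only on $n$.
\end{Th}

Two limitations should be stated. First, the kernels are not given by a closed formula. They come from optimal strategies in finite matrix games determined by $E$, followed in Theorem~\ref{Th.W} by a weak limit. Section~\ref{sec.ex} shows that the customary oscillation functionals give the wrong answer even for Ahlfors--David regular sets. Second, Peetre's theorem shows that part~(3) of Theorem~\ref{Th.W} cannot hold for the whole trace-space in general. We do not determine the closed sets for which it does.

Both theorems follow from a statement about the grid. A \emph{lattice cube} is a set $Q=2^km+\{0,\dots,2^k-1\}^n$ with $k\ge0$ and $m\in\Z^n$. Let $\G(Q)$ be the set of \emph{edges} of $Q$, that is, of pairs $\{x,y\}\subset Q$ at Euclidean distance one. For a pseudometric $\rho$ on $Q$ and an edge $e=\{x,y\}$, put $\rho(e):=\rho(x,y)$ and $\rho[Q]:=\sum_{e\in\G(Q)}\rho(e)$. For a partition $\Pa$ of $Q$, let $\cut(\Pa)$ be the number of edges whose ends lie in different parts.

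\begin{Th}\label{Th.part}
There is $C_0=C_0(n)$ such that for every lattice cube $Q_0$, every pseudometric $\rho$ on $Q_0$ and every $r>0$, there is a partition $\Pa$ of $Q_0$ into sets of $\rho$-diameter at most $r$ with
\begin{equation}
\cut(\Pa)\le C_0\,\rho[Q_0]/r .
\end{equation}
\end{Th}

For $n=2$ this is a case of the theorem of Klein, Plotkin and Rao \cite{KPR} on planar graphs. For general graphs a logarithm of the number of vertices is lost \cite{GVY}. Since every graph is a minor of a three-dimensional grid, the same loss occurs for $n\ge3$ if edges may carry arbitrary weights. So the proof has to use the isoperimetry of the unweighted grid. We have not found the case $n\ge3$ in the literature. Our argument is related in spirit to the boxing inequality \cite{Gus} and to density estimates for quasiminimal surfaces \cite{DS}.

The steps that follow Theorem~\ref{Th.part} use known ideas. The passage from partitions to retractions goes back to \cite{CKR,LN}, and the use of the minimax theorem to \cite{Moi,Eng,MM}. For general graphs, two-point formulas with uniform constants do not exist \cite{MM}.

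\textbf{Organization of the paper.}
\begin{itemize}
\item Section~\ref{sec.pre} collects notation and auxiliary facts.
\item Section~\ref{sec.part} contains the proof of Theorem~\ref{Th.part}.
\item In Section~\ref{sec.ext} we build extension operators and kernels at a fixed resolution.
\item In Section~\ref{sec.dir} we construct $\kappa$ and $\Pi$ and prove the direct trace theorem.
\item In Section~\ref{sec.proofs} we prove Theorems~\ref{Th.W} and~\ref{Th.BV}.
\item Section~\ref{sec.ex} gives examples and consequences.
\end{itemize}

\section{Preliminaries}\label{sec.pre}
The letter $C$, and the constants implicit in $\lesssim$ and $\approx$, depend only on $n$.

\subsection{Lattice cubes}
Two lattice cubes are either nested or disjoint. If $Q$ has side $l=2^k$, we put $a(Q):=l^{n-1}$. At most $2na(Q)$ edges of $\Z^n$ have exactly one end in $Q$. The \emph{density} of a set $U$ in $Q$ is $\#(U\cap Q)/\#Q$. We denote by $\partial_QU$ the set of edges in $\G(Q)$ with exactly one end in $U$.

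\begin{Lm}\label{Lm.P}
For every pseudometric $\rho$ on a lattice cube $Q$,
\begin{equation}\label{eq.P}
\frac1{(\#Q)^2}\sum_{x,y\in Q}\rho(x,y)\le\frac{\rho[Q]}{2a(Q)}.
\end{equation}
In particular, if $U$ has density $\theta$ in $Q$, then
\begin{equation}\label{eq.iso}
\#\partial_QU\ge4\theta(1-\theta)a(Q).
\end{equation}
\end{Lm}
\begin{proof}
Join $x$ to $y$ by changing the coordinates one after another, in a fixed order. Each edge is used by at most $l^{n+1}/2$ ordered pairs $(x,y)$, so \eqref{eq.P} follows from the triangle inequality. For \eqref{eq.iso}, take $\rho(x,y)=|\chi_U(x)-\chi_U(y)|$.
\end{proof}

We write $B(z,t):=\{x:\rho(x,z)<t\}$ and use three elementary facts.
\begin{enumerate}[label=(\textbf{P}\arabic*)]
\item\label{P1} For an edge $e$, the numbers $t$ such that $e$ has exactly one end in $B(z,t)$ form an interval of length at most $\rho(e)$.
\item\label{P2} If $\psi\ge0$ is $1$-Lipschitz with respect to $\rho$, then $\rho_\psi(x,y):=\min\{\rho(x,y),\psi(x)+\psi(y)\}$ is a pseudometric. It vanishes on edges on which $\psi$ vanishes.
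\item\label{P3} If $U_1,\dots,U_N\subset Q$ cover $Q$, then the sets $U_i\setminus\bigcup_{j<i}U_j$ form a partition $\Pa$ with $\cut(\Pa)\le\#\bigcup_i\partial_QU_i$.
\end{enumerate}

\subsection{Sobolev and $BV$ functions}
We recall the fine properties of $W^1_1(\R^n)$; see \cite{FZ} and \cite[Sections 4.8, 5.6.3 and 6.1.3]{EG}.

\begin{Th}\label{Th.fine}
Let $F\in W^1_1(\R^n)$.
\begin{enumerate}
\item $\Hm$-almost every point is a Lebesgue point of $\bar F$. Moreover, $\bar F$ is approximately differentiable Lebesgue-almost everywhere, with approximate gradient $\nabla F$.
\item If $F=\sum_jF_j$ and $\sum_j\|F_j\|_{W^1_1}<\infty$, then $\bar F=\sum_j\bar F_j$ $\Hm$-a.e.
\end{enumerate}
\end{Th}
Part (2) follows from the weak-type estimate for the $1$-capacity of the level sets of the maximal function, applied to $\sum_{j>N}|F_j|$. It shows that the kernel of $\Tr$ is closed. By part (1), $\nabla(\Tr F)=\nabla F$ at almost every point of $E$.

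We also use that closed balls of $BV(\R^n)$ are compact in $L_1^{\rm loc}(\R^n)$; see \cite{AFP}.

We denote by $x_I$ the center of $I\in\D_k$, and we write $I\sim J$ if $I,J\in\D_k$ share a face. A function $u:\D_k\to\R$ is identified with the corresponding step function, so that
\begin{equation}\label{eq.step}
\|u\|_{BV}=2^{-kn}\sum_I|u(I)|+2^{-k(n-1)}\sum_{I\sim J}|u(I)-u(J)|,
\end{equation}
where the second sum is over unordered pairs.

\section{Partitions of lattice cubes}\label{sec.part}
In this section we fix:
\begin{enumerate}[label=(\textbf{D}.3.\arabic*)]
\item a lattice cube $Q_0$, a pseudometric $\rho$ on $Q_0$, and $w:=\min\{\rho,1\}$;
\item the constants $\eta:=2^{-n-1}$ and $\eta_1:=2^{-n-4}$.
\end{enumerate}
All cubes are lattice cubes contained in $Q_0$, and all balls and diameters refer to $\rho$. An edge $e$ is \emph{short} if $\rho(e)<1$. A cube $R$ is \emph{regular} if
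\begin{equation}\label{eq.reg}
w[Q]\le9n\,a(Q)\qquad\text{for every cube }Q\subset R.
\end{equation}
We first treat the regular case, and then reduce the general case to it.

\subsection{Calm cubes and heavy pairs}
\begin{Def}
A cube $Q$ is \emph{calm} if there is a set $D_Q\subset Q$ of diameter less than $1$ and of density greater than $1/2$ in $Q$, with $\#\partial_QD_Q\le\eta a(Q)$. We fix one such set for each calm cube.

A pair $(Q,z)$, where $z\in Q_0$, is \emph{heavy} if
\begin{equation}
w[Q;z]:=\sum\bigl\{w(e):e\in\G(Q),\ e\cap B(z,2)\ne\emptyset\bigr\}>\eta_1a(Q).
\end{equation}
\end{Def}
One-point cubes are calm. By \eqref{eq.iso}, the density of $D_Q$ in $Q$ is at least $1-\eta/2\ge7/8$.

\begin{Lm}\label{Lm.heavy}
Suppose that $Q\neq Q_0$ is calm and its parent $\widehat Q$ is not. Then $(\widehat Q,z)$ is heavy for every $z\in D_Q$.
\end{Lm}
\begin{proof}
Suppose that $w[\widehat Q;z]\le\eta_1a(\widehat Q)$. Put $\psi:=(2-\rho(\cdot,z))_+$ and $\tilde\rho:=\min\{\rho_\psi,1\}$. By \ref{P2}, $\tilde\rho$ is a pseudometric and $\tilde\rho[\widehat Q]\le w[\widehat Q;z]$. By \eqref{eq.P}, the mean of $\tilde\rho$ over $\widehat Q\times\widehat Q$ is at most $\eta_1/2$.

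The density of $D_Q$ in $\widehat Q$ exceeds $2^{-n-1}$. Hence there is $x_0\in D_Q$ such that the mean of $\tilde\rho(x_0,\cdot)$ over $\widehat Q$ is at most $2^n\eta_1=1/16$. Since $\psi(x_0)>1$, we have $\tilde\rho(x_0,\cdot)=w(x_0,\cdot)$. By Chebyshev's inequality, $B(x_0,1/4)$ has density at least $3/4$ in $\widehat Q$.

For $t\in(1/4,1/2)$, the ball $B(x_0,t)$ lies in $B(z,2)$ and has diameter less than $1$. By \ref{P1},
\begin{equation}
\int_{1/4}^{1/2}\#\partial_{\widehat Q}B(x_0,t)\,dt\le w[\widehat Q;z]\le\eta_1a(\widehat Q).
\end{equation}
So $\#\partial_{\widehat Q}B(x_0,t)\le4\eta_1a(\widehat Q)\le\eta a(\widehat Q)$ for some such $t$. Thus $\widehat Q$ is calm, a contradiction.
\end{proof}

\begin{Lm}\label{Lm.cross}
Let $x\in Q$, and suppose that all cubes $M$ with $x\in M\subset Q$ are calm. Let $U\supset D_Q$ and $x\notin U$. Then for one of these cubes $M$, the set $\partial_MU$ contains at least $\eta a(M)$ short edges.
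\end{Lm}
\begin{proof}
The density of $U$ is $0$ in $\{x\}$ and exceeds $1/2$ in $Q$. Let $M$ be the smallest cube with $x\in M\subset Q$ in which it exceeds $1/2$. In one child of $M$ it is at most $1/2$, so in $M$ it is at most $1-2^{-n-1}$.

Therefore $V:=U\cap D_M$ has density in $[3/8,\,1-2^{-n-1}]$ in $M$. By \eqref{eq.iso}, $\#\partial_MV\ge2^{-n}a(M)=2\eta a(M)$. At most $\eta a(M)$ of these edges belong to $\partial_MD_M$. Each of the others has both ends in $D_M$, so it is short and belongs to $\partial_MU$.
\end{proof}

\subsection{The regular case}
We put
\begin{equation}
C_1:=1+\frac{18n}{\eta_1},\qquad L:=\frac{18nC_1}{\eta},\qquad A:=2\Bigl(2C_1+\frac{4n}{\eta_1}+1\Bigr).
\end{equation}

\begin{Prop}\label{Prop.reg}
If $Q_0$ is regular, then it has a partition $\Pa$ into sets of diameter at most $4L$ with $\cut(\Pa)\le Aw[Q_0]$.
\end{Prop}
\begin{proof}
We argue by induction on the side of $Q_0$. The claim is trivial for a one-point cube.

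\emph{Step 1.} List the heavy pairs in order of nonincreasing side. Going through the list, select $(Q,y)$ unless some pair $(R,z)$ selected earlier satisfies $Q\subset R$ and $\rho(y,z)<4$. Let $\mathcal S$ be the family of selected pairs.

If the cubes of two selected pairs intersect, then the corresponding balls of radius $2$ are disjoint. So each edge contributes to $w[R;z]$ for at most two pairs $(R,z)\in\mathcal S$, and
\begin{equation}\label{eq.pack}
\sum_{(R,z)\in\mathcal S}a(R)\le\frac2{\eta_1}w[Q_0].
\end{equation}
If $Q_0$ is calm, let $\mathcal S'$ be $\mathcal S$ together with one pair $(Q_0,z_0)$, where $z_0\in D_{Q_0}$. Otherwise let $\mathcal S':=\mathcal S$. By \eqref{eq.reg} and \eqref{eq.pack},
\begin{equation}\label{eq.pack2}
\sum_{(R,z)\in\mathcal S'}w[R]\le C_1w[Q_0].
\end{equation}

\emph{Step 2.} Let $(R,z)\in\mathcal S'$. By \ref{P1}, there is $t\in(L,2L)$ such that, for $U_{R,z}:=R\cap B(z,t)$, the set $\partial_RU_{R,z}$ contains at most $w[R]/L$ short edges. At most $w[R]$ edges of $R$ are not short. Hence
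\begin{equation}\label{eq.bdU}
\#\partial_{Q_0}U_{R,z}\le2w[R]+2na(R),
\end{equation}
and the last term can be omitted if $R=Q_0$.

Let $N$ be the set of all short edges that belong to $\partial_RU_{R,z}$ for some $(R,z)\in\mathcal S'$. By \eqref{eq.pack2}, $\#N\le C_1w[Q_0]/L$. Let $\mathcal M$ be the family of maximal cubes $M$ with $\#(N\cap\G(M))\ge\eta a(M)$. These cubes are disjoint, so
\begin{equation}\label{eq.M}
\sum_{M\in\mathcal M}a(M)\le\frac{\#N}{\eta}\le\frac{w[Q_0]}{18n}.
\end{equation}
By \eqref{eq.reg}, it follows that $\sum_Ma(M)\le a(Q_0)/2$ and $\sum_Mw[M]\le w[Q_0]/2$. In particular, $Q_0\notin\mathcal M$.

\emph{Step 3.} We claim that the sets $U_{R,z}$ and the cubes $M\in\mathcal M$ cover $Q_0$. Fix $x\in Q_0$. Let $Q\ni x$ be the largest cube such that all cubes $M$ with $x\in M\subset Q$ are calm.

If $Q=Q_0$, put $(R,z):=(Q_0,z_0)$. Otherwise, pick $y\in D_Q$. By Lemma~\ref{Lm.heavy} the pair $(\widehat Q,y)$ is heavy, so there is $(R,z)\in\mathcal S$ with $\widehat Q\subset R$ and $\rho(y,z)<4$. In both cases $Q\subset R$ and $D_Q\subset R\cap B(z,5)\subset U_{R,z}$.

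If $x\notin U_{R,z}$, then Lemma~\ref{Lm.cross} gives a cube $M$ with $x\in M\subset R$ that contains at least $\eta a(M)$ edges of $N$. So $x$ lies in a cube of $\mathcal M$. This proves the claim.

\emph{Step 4.} Each $M\in\mathcal M$ is regular and smaller than $Q_0$. By induction, it has a partition $\Pa_M$ into sets of diameter at most $4L$ with $\cut(\Pa_M)\le Aw[M]$. Apply \ref{P3} to the cover formed by the sets $U_{R,z}$ and the parts of all the $\Pa_M$. By \eqref{eq.pack}--\eqref{eq.M}, the resulting partition satisfies
\begin{equation}
\begin{split}
\cut(\Pa)&\le2C_1w[Q_0]+\frac{4n}{\eta_1}w[Q_0]+\sum_{M\in\mathcal M}\bigl(2na(M)+Aw[M]\bigr)\\
&\le\Bigl(2C_1+\frac{4n}{\eta_1}+1+\frac A2\Bigr)w[Q_0]=Aw[Q_0].
\end{split}
\end{equation}
All its parts have diameter at most $4L$.
\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem~\ref{Th.part}]
After multiplying $\rho$ by $4L/r$, it suffices to find a partition into sets of diameter at most $4L$ with $\cut(\Pa)\le(2A+1)w[Q_0]$. We prove this for all pseudometrics on $Q_0$, by induction on the integer part of $w[Q_0]$.

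If $w[Q]<4na(Q)$ for all cubes $Q$, then Proposition~\ref{Prop.reg} applies. This includes the case $w[Q_0]<1$.

Otherwise, let $Q$ be a minimal cube with $w[Q]\ge4na(Q)$. It has $2^n$ children $Q'$, each with $a(Q')=2^{1-n}a(Q)$, and $na(Q)$ edges join different children. By minimality, $w[Q]\le8na(Q)+na(Q)$. So $Q$ is regular, and Proposition~\ref{Prop.reg} gives a partition $\Pa_Q$ of $Q$ with $\cut(\Pa_Q)\le Aw[Q]$.

Define a pseudometric $\rho'$ as follows. It equals $0$ if both points lie in $Q$, it equals $\rho$ if neither does, and it equals $1+\operatorname{diam}Q_0$ if exactly one does. For $w':=\min\{\rho',1\}$ we have
\begin{equation}
w'[Q_0]\le w[Q_0]-w[Q]+2na(Q)\le w[Q_0]-\tfrac12w[Q]\le w[Q_0]-1 .
\end{equation}
Let $\Pa'$ be the partition given by the induction hypothesis for $\rho'$. Let $\Pa$ consist of the parts of $\Pa_Q$ and the sets $P\setminus Q$, $P\in\Pa'$. All these sets have $\rho$-diameter at most $4L$. Since $2na(Q)\le w[Q]/2$,
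\begin{equation}
\cut(\Pa)\le(2A+1)\bigl(w[Q_0]-\tfrac12w[Q]\bigr)+\tfrac12w[Q]+Aw[Q]=(2A+1)w[Q_0].
\end{equation}
This completes the induction.
\end{proof}

\section{Extension operator}\label{sec.ext}
The goal of this section is a linear extension operator and a two-point formula for step functions, with constants independent of the resolution.

\subsection{Retractions of lattice cubes}
In this subsection we fix a lattice cube $Q_0$ and a nonempty set $T\subset Q_0$. A \emph{retraction} is a map $\pi:Q_0\to T$ that is the identity on $T$.

\begin{Prop}\label{Prop.retr}
For every pseudometric $\rho$ on $Q_0$ there is a retraction $\pi$ with
\begin{equation}\label{eq.retr}
\sum_{\{x,y\}\in\G(Q_0)}\rho(\pi x,\pi y)\le C\rho[Q_0].
\end{equation}
\end{Prop}
\begin{proof}
\emph{Step 1.} Put $h(x):=\min_{\xi\in T}\rho(x,\xi)$. For $j\in\Z$, let
\begin{equation}
\psi_j:=\bigl(\min\{h-2^{j-1},\,2^{j+3}-h\}\bigr)_+,\qquad\rho_j:=\rho_{\psi_j}.
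\end{equation}
At each point at most four of the $\psi_j$ are nonzero, so $\sum_j\rho_j[Q_0]\le8\rho[Q_0]$. By Theorem~\ref{Th.part}, there is a partition $\Pa_j$ of $Q_0$ into sets of $\rho_j$-diameter at most $2^{j-1}$ with $\cut(\Pa_j)\le C_02^{1-j}\rho_j[Q_0]$.

We label the ends of each edge so that $h(x)\le h(y)$. For $\tau\in[1,2)$, put
\begin{equation}
\Sigma(\tau):=\sum_{\{x,y\}\in\G(Q_0)}\ \sum_{j\in\Z}\tau2^j\chi_{(h(x),h(y)]}(\tau2^j).
\end{equation}
Then $\int_1^2\Sigma(\tau)\,d\tau/\tau=\sum(h(y)-h(x))\le\rho[Q_0]$. Fix $\tau$ with $\Sigma(\tau)\le2\rho[Q_0]$, and let $S_j:=\{\tau2^j\le h<\tau2^{j+1}\}$.

\emph{Step 2.} On $S_j$ we have $\psi_j\ge2^{j-1}$. So if $x,y\in S_j$ and $\rho_j(x,y)\le2^{j-1}$, then $\rho(x,y)=\rho_j(x,y)$. Thus each nonempty set $P\cap S_j$, $P\in\Pa_j$, has $\rho$-diameter at most $2^{j-1}$. Pick a point in it, and let $\pi$ map the whole set to a point of $T$ nearest to the chosen point. If $h(x)=0$, let $\pi x$ be a point of $T$ at distance $0$ from $x$, with $\pi x=x$ for $x\in T$.

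For $x\in S_j$ we get $\rho(x,\pi x)\le h(x)+2^j\le2h(x)$. Hence $\rho(x,\pi x)\le2h(x)$ for all $x$, and every edge satisfies
\begin{equation}\label{eq.edge}
\rho(\pi x,\pi y)\le\rho(x,y)+2h(x)+2h(y)\le3\rho(x,y)+4h(x).
\end{equation}

\emph{Step 3.} It remains to sum $h(x)$ over the edges with $\pi x\ne\pi y$ and $h(x)>0$. The edges whose ends lie in different sets $S_j$ contribute at most $\Sigma(\tau)$. If both ends lie in $S_j$, then $h(x)<2^{j+2}$ and the edge is cut by $\Pa_j$. These edges contribute at most
\begin{equation}
\sum_j2^{j+2}\cut(\Pa_j)\le8C_0\sum_j\rho_j[Q_0]\le64C_0\rho[Q_0].
\end{equation}
Together with \eqref{eq.edge}, this gives \eqref{eq.retr}.
\end{proof}

\begin{Th}\label{Th.grid}
There are a positive linear operator $\Lambda:\R^T\to\R^{Q_0}$ with $(\Lambda v)|_T=v$, and a symmetric function $b:T\times T\to[0,\infty)$, such that for all $v\in\R^T$ and $u\in\R^{Q_0}$,
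\begin{align}
\sum_{\{x,y\}\in\G(Q_0)}|\Lambda v(x)-\Lambda v(y)|&\le\sum_{\xi,\zeta\in T}b(\xi,\zeta)|v(\xi)-v(\zeta)|,\label{eq.g1}\\
\sum_{\xi,\zeta\in T}b(\xi,\zeta)|u(\xi)-u(\zeta)|&\le C\sum_{\{x,y\}\in\G(Q_0)}|u(x)-u(y)|.\label{eq.g2}
\end{align}
\end{Th}
\begin{proof}
The pseudometrics with $\rho[Q_0]\le1$ form a compact convex polytope. There are finitely many retractions, and the left-hand side of \eqref{eq.retr} is linear in $\rho$. By Proposition~\ref{Prop.retr} and the minimax theorem, there is a random retraction $\pi$ such that
\begin{equation}\label{eq.minimax}
\mathbb E\sum_{\{x,y\}\in\G(Q_0)}\rho(\pi x,\pi y)\le C\rho[Q_0]\qquad\text{for every pseudometric }\rho.
\end{equation}
Put $\Lambda v(x):=\mathbb E\,v(\pi x)$. Let $2b(\xi,\zeta)$ be the expected number of ordered pairs $(x,y)$ with $\{x,y\}\in\G(Q_0)$, $\pi x=\xi$ and $\pi y=\zeta$. Then \eqref{eq.g1} is the triangle inequality, and \eqref{eq.g2} is \eqref{eq.minimax} for $\rho(x,y)=|u(x)-u(y)|$.
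\end{proof}

\subsection{Extension of step functions}
We now localize Theorem~\ref{Th.grid} to take account of the $L_1$-norm.

\begin{Prop}\label{Prop.step}
Let $k\ge0$ and $T\subset\D_k$. There are $\kappa_k:T\to[0,\infty)$, a symmetric $\Pi_k:T\times T\to[0,\infty)$, and a positive linear operator $\mathcal L_k:\R^T\to\R^{\D_k}$ with $(\mathcal L_kv)|_T=v$, such that the functional
\begin{equation}
\N_k(v):=\sum_{I\in T}\kappa_k(I)|v(I)|+\sum_{I,J\in T}\Pi_k(I,J)|v(I)-v(J)|
\end{equation}
satisfies
\begin{equation}\label{eq.stepest}
\|\mathcal L_kv\|_{BV}\le5\N_k(v),\qquad\N_k(u|_T)\le C\|u\|_{BV}
\end{equation}
for all $v\in\R^T$ and $u\in\R^{\D_k}$. Moreover, $\Pi_k(I,J)=0$ if $|x_I-x_J|>2\sqrt n$.
\end{Prop}
\begin{proof}
For $m\in\Z^n$, put $\varphi_m(I):=\prod_{i=1}^n(1-|(x_I)_i-m_i|)_+$. Then $\sum_m\varphi_m=1$, and $|\varphi_m(I)-\varphi_m(J)|\le2^{-k}$ for $I\sim J$. Let $K_m$ be the family of cubes of $\D_k$ contained in $m+[-2,2)^n$. It is a copy of a lattice cube of side $2^{k+2}$, and $\varphi_m$ vanishes on its outer layer.

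Apply Theorem~\ref{Th.grid} to
\begin{equation}
T_m:=\{I\in K_m:\ I\in T\text{ or }\varphi_m(I)=0\}.
\end{equation}
This gives $\Lambda_m$ and $b_m$; we extend $b_m$ by zero. For $v\in\R^T$, regard $\varphi_mv$ as a function on $T_m$, equal to zero where $\varphi_m=0$. Then $\Lambda_m(\varphi_mv)$ vanishes on the outer layer of $K_m$, and we extend it by zero. For $I,J\in T$, define
\begin{equation}
\begin{gathered}
\mathcal L_kv:=\sum_m\Lambda_m(\varphi_mv),\qquad
\Pi_k(I,J):=2^{-k(n-1)}\sum_mb_m(I,J)\min\{\varphi_m(I),\varphi_m(J)\},\\
\kappa_k(I):=2\cdot2^{-k(n-1)}\sum_m\sum_{J'\in T_m}b_m(I,J')\bigl(\varphi_m(I)-\varphi_m(J')\bigr)_+ .
\end{gathered}
\end{equation}
The operator $\mathcal L_k$ is positive and linear, $(\mathcal L_kv)|_T=v$, and $\Pi_k$ has the stated support.

For $\varphi_m(I)\ge\varphi_m(J)$ we use the identity
\begin{equation}\label{eq.prod}
(\varphi_mu)(I)-(\varphi_mu)(J)=\varphi_m(J)\bigl(u(I)-u(J)\bigr)+\bigl(\varphi_m(I)-\varphi_m(J)\bigr)u(I).
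\end{equation}
If $I,J\in T_m$, its terms with nonzero coefficients involve only cubes from $T$. So \eqref{eq.g1} and \eqref{eq.prod} show that the sum over $m$ of the total variations of $\Lambda_m(\varphi_mv)$ is at most $\N_k(v)$. Each of these functions vanishes outside a cube of side $4$, so its $L_1$-norm is at most four times its total variation. This proves the first inequality in \eqref{eq.stepest}.

Solving \eqref{eq.prod} for its last term, we get
\begin{equation}
\N_k(u|_T)\le2^{-k(n-1)}\sum_m\sum_{I,J\in T_m}b_m(I,J)\Bigl(|(\varphi_mu)(I)-(\varphi_mu)(J)|+2|u(I)-u(J)|\Bigr).
\end{equation}
Apply \eqref{eq.g2} to $\varphi_mu$ and to $u$. Since the families $K_m$ have bounded overlap, \eqref{eq.step} yields the second inequality.
\end{proof}

\section{The direct trace theorem}\label{sec.dir}
In this section we fix:
\begin{enumerate}[label=(\textbf{D}.5.\arabic*)]
\item a closed set $E\subset\R^n$ and the families $T_k:=\{I\in\D_k:\dist(I,E)\le2^{1-k}\}$;
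\item the objects $\kappa_k$, $\Pi_k$, $\mathcal L_k$ and $\N_k$ given by Proposition~\ref{Prop.step} for $T=T_k$.
\end{enumerate}
For $F\in C_c^\infty(\R^n)$, let $F_k$ be the step function with $F_k(I):=F(x_I)$, and write $\N_k(F):=\N_k(F_k|_{T_k})$. By \eqref{eq.step} and the convergence of Riemann sums, $\limsup_k\|F_k\|_{BV}\le\sqrt n\,\|F\|_{W^1_1}$. Hence
\begin{equation}\label{eq.limsup}
\limsup_{k\to\infty}\N_k(F)\le C\|F\|_{W^1_1}.
\end{equation}

\subsection{Construction of the measures}
\begin{Prop}\label{Prop.limit}
There are a Radon measure $\kappa$ on $E$, a symmetric Radon measure $\Pi$ on $\{(x,y)\in E\times E:x\ne y\}$, and a subsequence of indices $k$ along which, for every $F\in C_c^\infty(\R^n)$, the limit $\lim_k\N_k(F)$ exists and satisfies
\begin{equation}\label{eq.limit}
\lim_k\N_k(F)\le C\N_E(F|_E),\qquad\N_E(F|_E)\le C\|F\|_{W^1_1}.
\end{equation}
\end{Prop}
\begin{proof}
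\emph{Step 1.} Consider the locally compact space
\begin{equation}
Y:=\bigl\{(x,y,\omega)\in\R^n\times\R^n\times S^{n-1}:\ x-y=|x-y|\,\omega,\ |x-y|\le2\sqrt n\bigr\}.
\end{equation}
Let $\mu_k$ be the measure on $Y$ that gives mass $\Pi_k(I,J)|x_I-x_J|$ to the point over $(x_I,x_J)$, for all $I\ne J$. We regard $\kappa_k$ as a measure on the centers $x_I$.

Apply \eqref{eq.limsup} to $g$ and to the functions $x_ig$, where $g\in C_c^\infty$ equals $1$ on a large ball. This shows that $\kappa_k$ and $\mu_k$ are locally uniformly bounded. Pass to a subsequence along which $\kappa_k\to\kappa$ and $\mu_k\to\mu$ vaguely. Since $E$ is closed, $\kappa$ is supported in $E$ and $\mu$ is supported over $E\times E$.

Let $\Pi$ be the image of the restriction of $|x-y|^{-1}\mu$ to $\{x\ne y\}$ under the map $(x,y,\omega)\mapsto(x,y)$. It is symmetric. Let $\mu_0$ be the restriction of $\mu$ to $\{x=y\}$, viewed as a measure on $E\times S^{n-1}$.

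For $F\in C_c^\infty$, the function
\begin{equation}
(x,y,\omega)\mapsto\Bigl|\int_0^1\nabla F(y+t(x-y))\cdot\omega\,dt\Bigr|
\end{equation}
is continuous and compactly supported on $Y$. It equals $|F(x)-F(y)|/|x-y|$ when $x\ne y$. Therefore
\begin{equation}\label{eq.three}
\lim_k\N_k(F)=\int|F|\,d\kappa+\iint|F(x)-F(y)|\,d\Pi+\int|\nabla F(x)\cdot\omega|\,d\mu_0 .
\end{equation}
With \eqref{eq.limsup}, this gives the second inequality in \eqref{eq.limit}.

\emph{Step 2.} By \eqref{eq.limsup}, the last term of \eqref{eq.three} is at most $C\|F\|_{W^1_1}$. Take $F=\varepsilon g(x)\sin(x_i/\varepsilon+\vartheta)$ with $0\le g\in C_c^\infty$. Averaging over $\vartheta\in[0,2\pi]$ and letting $\varepsilon\to0$, we get
\begin{equation}
\int g(x)|\omega_i|\,d\mu_0\le C\int g\,dx .
\end{equation}
Summing over $i$, we see that the first marginal of $\mu_0$ is at most $C$ times Lebesgue measure. This marginal is supported in $E$. So the last term of \eqref{eq.three} is at most $C\int_E|\nabla F|\,dx$, which proves the first inequality in \eqref{eq.limit}.
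\end{proof}

\subsection{The estimate for general traces}
\begin{Th}\label{Th.direct}
The measure $\kappa$ and the marginals of $\Pi$ vanish on $\Hm$-null sets. For every $F\in W^1_1(\R^n)$,
\begin{equation}\label{eq.direct}
\N_E(\Tr F)\le C\|F\|_{W^1_1}.
\end{equation}
\end{Th}
\begin{proof}
Let $Z$ be a compact set with $\Hm(Z)=0$. For each $j$, cover $Z$ by finitely many balls centered in $Z$, with radii $r_i<1/j$ and $\sum_ir_i^{n-1}<1/j$. Take smooth functions $0\le g_i\le1$ that equal $1$ on these balls, are supported in the doubled balls, and satisfy $|\nabla g_i|\lesssim1/r_i$.

The functions $G_j:=1-\prod_i(1-g_i)$ tend to $\chi_Z$ pointwise, and $\|G_j\|_{W^1_1}\lesssim1/j$. By \eqref{eq.limit} and Fatou's lemma,
\begin{equation}\label{eq.null}
\kappa(Z)=0,\qquad\Pi\bigl(Z\times(\R^n\setminus Z)\bigr)=0.
\end{equation}

Now let $Z_0$ be a Borel $\Hm$-null set. Every compact subset of $\{(x,y):x\in Z_0,\ x\ne y\}$ is covered by finitely many sets $Z\times(\R^n\setminus Z)$ with $Z\subset Z_0$ compact. So \eqref{eq.null} and inner regularity give the first assertion.

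For \eqref{eq.direct}, choose smooth compactly supported functions that tend to $F$ in $W^1_1$. By Theorem~\ref{Th.fine}, a subsequence tends to $\bar F$ $\Hm$-a.e. The first assertion allows us to apply Fatou's lemma to the last two terms of \eqref{eq.N}, and \eqref{eq.limit} bounds them by $C\|F\|_{W^1_1}$. The first term is $\int_E|\nabla F|\,dx$.
\end{proof}

\section{Proofs of the main results}\label{sec.proofs}
For Theorem~\ref{Th.W} we keep the data of Section~\ref{sec.dir}, and $k$ runs through the subsequence from Proposition~\ref{Prop.limit}.

\begin{Lm}\label{Lm.H}
There are linear maps $H_k:C_c^\infty(\R^n)\to W^1_1(\R^n)$ with $\Tr H_kF=F|_E$ and
\begin{equation}\label{eq.H}
\limsup_k\|H_kF\|_{W^1_1}\le C\N_E(F|_E).
\end{equation}
\end{Lm}
\begin{proof}
Let $\sigma_k$ be a standard mollifier supported in the ball of radius $2^{-k}$. Put $\chi_k:=(1-2^k\dist(\cdot,E))_+$ and
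\begin{equation}
H_kF:=\sigma_k*\mathcal L_k(F_k|_{T_k})+\chi_k\cdot(F-\sigma_k*F_k).
\end{equation}
This function is continuous. Since $\mathcal L_k(F_k|_{T_k})=F_k$ on the cubes of $T_k$, the two convolutions agree on $E$. Hence $H_kF=F$ on $E$.

By \eqref{eq.stepest}, the first term has $W^1_1$-norm at most $5\N_k(F)$. Let $M_k(x)$ be the maximum of $|\nabla F|$ over the ball of radius $(1+\sqrt n)2^{-k}$ centered at $x$. Then
\begin{equation}
2^k|F-\sigma_k*F_k|+|\nabla(F-\sigma_k*F_k)|\lesssim M_k .
\end{equation}
So the second term has norm at most $C\int_{\{\chi_k>0\}}M_k\,dx$. Since $E$ is closed and $\nabla F$ is continuous with compact support, this integral tends to $\int_E|\nabla F|\,dx$. Now \eqref{eq.H} follows from \eqref{eq.limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th.W}]
The assertion on null sets and the first inequality in \eqref{eq.main} follow from Theorem~\ref{Th.direct}. For $\phi=F|_E$ with $F\in C_c^\infty$, the second inequality follows from Lemma~\ref{Lm.H}. Such functions are dense in $W^1_1|_E$, and $\N_E$ is a continuous seminorm on this space by the first inequality. This proves (2).

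We turn to (1). Let $\phi=\Tr F$. Write $F=\sum_jG_j$ with $G_j\in C_c^\infty$ and $\sum_j\|G_j\|_{W^1_1}<\infty$. By Theorems~\ref{Th.fine} and~\ref{Th.direct}, the functions $\phi_j:=G_j|_E$ have the required properties.

Conversely, let $\phi_j$ be as in (1). Each $\phi_j$ has a compactly supported Lipschitz extension, so it is a trace. By (2), it has an extension $G_j$ with $\|G_j\|_{W^1_1}\le C\N_E(\phi_j)+2^{-j}$. By Theorem~\ref{Th.fine}, $\Tr\sum_jG_j=\sum_j\phi_j=\phi$.

For (3), let $\|\cdot\|$ denote the norm of $W^1_1|_E$. Choose extensions of the elements of a basis of $V$, and approximate them closely enough by functions in $C_c^\infty$. This gives linear maps $S:V\to C_c^\infty$ and $R:V\to W^1_1(\R^n)$ with
\begin{equation}
\Tr(S\phi+R\phi)=\phi,\qquad\|R\phi\|_{W^1_1}\le\|\phi\|\qquad(\phi\in V).
\end{equation}
In particular, $\|\Tr S\phi\|\le2\|\phi\|$. Each operator $\Ext_k:=H_kS+R$ is a linear right inverse of $\Tr$ on $V$. By \eqref{eq.H} and \eqref{eq.main}, $\limsup_k\|\Ext_k\phi\|_{W^1_1}\le C\|\phi\|$ for each $\phi\in V$. Applying this on a finite $\frac12$-net of the unit sphere of $V$, we get $\|\Ext_k\|\le4C$ for large $k$.
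\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th.BV}]
Now let $\kappa_k$, $\Pi_k$, $\mathcal L_k$ and $\N_k$ be given by Proposition~\ref{Prop.step} for $T=\D_k(E)$. For $\phi\in L_1(E)$, put $v_k(I):=\phi_I$. Then the quantity in \eqref{eq.NBV} is $\mathcal B(\phi):=\sup_k\N_k(v_k)$.

\emph{Step 1.} Let $F\in BV(\R^n)$ equal $\phi$ a.e.\ on $E$, and let $m_I$ be the mean of $F$ over $I$. Put $u(I):=\phi_I$ for $I\in\D_k(E)$, and $u(I):=m_I$ otherwise. Then $|u(I)|\le2|I|^{-1}\int_I|F|$. By the Poincar\'e inequality, for $I\sim J$,
\begin{equation}
|u(I)-m_I|\lesssim2^{k(n-1)}|DF|(\operatorname{int}I),\qquad|m_I-m_J|\lesssim2^{k(n-1)}|DF|(\operatorname{int}(I\cup J)).
\end{equation}
So $\|u\|_{BV}\lesssim\|F\|_{BV}$ by \eqref{eq.step}. By \eqref{eq.stepest}, $\mathcal B(\phi)\lesssim\|\phi\|_{BV|_E}$.

\emph{Step 2.} Suppose that $\mathcal B(\phi)<\infty$. By \eqref{eq.stepest}, the functions $\mathcal L_kv_k$ lie in the ball of radius $5\mathcal B(\phi)$ in $BV(\R^n)$. This ball is compact in $L_1^{\rm loc}$. Fix once and for all a free ultrafilter on the nonnegative integers, and let $\Ext\phi$ be the $L_1^{\rm loc}$-limit of $\mathcal L_kv_k$ along it. Then $\Ext$ is linear and positive, and $\|\Ext\phi\|_{BV}\le5\mathcal B(\phi)$.

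By the Lebesgue differentiation theorem, for almost every $x\in E$ the cube $I\in\D_k$ containing $x$ belongs to $\D_k(E)$ for all large $k$, and $\phi_I\to\phi(x)$. Thus $\mathcal L_kv_k\to\phi$ a.e.\ on $E$, and so $\Ext\phi=\phi$ a.e.\ on $E$. Together with Step~1, this proves all the assertions.
\end{proof}

\section{Examples}\label{sec.ex}

\subsection{Ahlfors--David regular sets}
The measures in Theorem~\ref{Th.W} are not unique. For a hyperplane, Gagliardo's theorem says that \eqref{eq.main} holds with $\kappa=\Hm\lfloor_E$ and $\Pi=0$.

For other regular sets one might expect the functionals of \cite{Ch1} to remain valid at $s=p=1$. Let $E$ be Ahlfors--David $d$-regular. If the cube with center $x$ and side $2^{1-k}$ meets $E$, let $\mathcal E_k(\phi,x)$ be the mean oscillation of $\phi$, with respect to $\mathcal H^d\lfloor_E$, on the doubled cube. Otherwise let $\mathcal E_k(\phi,x):=0$. For every value of the index $q$, the Lizorkin--Triebel type functional of \cite{Ch1} dominates
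\begin{equation}\label{eq.osc}
\int_{\R^n}\sup_{k\ge0}2^k\mathcal E_k(\phi,x)\,dx .
\end{equation}

\textit{Example 1.} The quantity \eqref{eq.osc} is not bounded by the trace norm. Let $K$ be the middle-third Cantor set. The set $E:=\R^{n-1}\times K$ is $d$-regular with $d=n-1+\log2/\log3>n-1$.

Let $\Delta_i$ be the interval of generation $i$ that contains $1/4$, and let $c_j$ be the midpoint of $\Delta_j$. Fix $g\in C_c^\infty$ equal to $1$ on $[-5,5]^n$, and put $\phi_j:=g\chi_{\{x_n>c_j\}}$ on $E$. Since $c_j\notin K$, the jump can be smoothed inside a gap of $K$. So the trace norms of the $\phi_j$ are bounded.

The ternary digits of $1/4$ alternate between $0$ and $2$. Hence, for $i\le j-2$, the interval $\Delta_i$ contains an interval of generation $i+2$ on each side of $c_j$. Let $|x_1|,\dots,|x_{n-1}|\le1$, and let $t:=|x_n-c_j|$ lie in $[3^{2-j},1/2]$. Choose $k$ with $2t\le2^{-k}<4t$, and $i$ with $3^{-i}\le t<3^{1-i}$. Then $\phi_j$ takes each of the values $0$ and $1$ on a fixed proportion of the part of $E$ in the relevant cube. So $2^k\mathcal E_k(\phi_j,x)\gtrsim1/t$, and \eqref{eq.osc} grows at least linearly in $j$.

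\subsection{Other consequences}
\textit{Example 2.} By \eqref{eq.main}, the map
\begin{equation}
\phi\mapsto\bigl(\nabla\phi,\ \phi,\ \phi(x)-\phi(y)\bigr)\in L_1(E)^n\oplus L_1(\kappa)\oplus L_1(\Pi)
\end{equation}
is an isomorphic embedding. So, although $W^1_1|_E$ is defined as a quotient, it embeds in an $L_1$-space for every closed set $E$, with distortion depending only on $n$.

\textit{Example 3.} Give capacity one to each edge of a lattice cube $Q_0$, and choose any pairs $(s_i,t_i)$ of distinct points. Let $\Phi$ be the maximal total value of a multicommodity flow between these pairs. By linear programming duality, there is a path pseudometric $\rho$ with $\rho(s_i,t_i)\ge1$ for all $i$ and $\rho[Q_0]\le\Phi$. Theorem~\ref{Th.part} with $r=1/2$ shows that all the pairs can be separated by deleting at most $2C_0\Phi$ edges. Thus the logarithm in the max-flow min-multicut theorem of \cite{GVY} can be removed for unit-capacity grids of every dimension.

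\end{document}
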